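\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.25in]{geometry}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sss}{\mathrm{ss}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
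\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\numberwithin{equation}{section}

\title{Theta Functions and Supersingular Automorphic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a curve over a finite field $\Fq$ of characteristic $p$ we show that the generalized theta functions of level $q-1$ embed into the space of unramified mod $p$ automorphic forms, and that they are supersingular at every place. A single system of mod $p$ Hecke eigenvalues therefore has multiplicity at least a Verlinde number. We deduce that, for large $q$, a positive proportion of the unramified cuspidal representations of $\GL_n$ are supersingular at every place. For $\GL_2$ in genus two the proportion is asymptotically at least one third. In every rank and genus $\geq 2$ it tends to one exponentially fast in $[\Fq : \mathbb{F}_p]$.
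\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\Fq$, where $q = p^f$. Let $F$ be its function field and $\mathbb{A}$ its ring of adeles. For a closed point $x$ we write $\kappa_x$ for the residue field and $q_x$ for its cardinality. If $G$ is a split reductive group, an unramified mod $p$ automorphic form is a function
$$\phi \colon \Bun_G(\Fq) = G(F) \backslash G(\mathbb{A}) / \textstyle\prod_x G(\cO_x) \longrightarrow \Fb.$$

The mod $p$ geometric Satake equivalence of Cass \cite{Cass} singles out a basis for the Hecke operators on such forms. The simple objects of his category are shifted constant sheaves on the affine Schubert varieties $\Gr_{\leq \mu}$, so the corresponding operators are
$$(T_{\mu,x} \phi)(h) = \sum_{y \in \Gr_{\leq \mu}(\kappa_x)} \phi(hy).$$
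They satisfy $T_{\mu,x} T_{\nu,x} = T_{\mu+\nu,x}$ by \cite[Theorems 1.2 and 1.3]{Cass}. In keeping with the local terminology of \cite{Herzig}, we call $\phi$ \emph{supersingular at $x$} if $T_{\mu,x} \phi = 0$ for every non-central dominant cocharacter $\mu$. We call $\phi$ \emph{supersingular} if this holds at every $x$.

Since this imposes infinitely many conditions, one might expect supersingular forms to be rare. We show that they are abundant, and we construct them from algebraic geometry.

Suppose $G$ is simply connected and almost simple, and let $\cL$ be the positive generator of $\Pic(\Bun_G)$. The sections of $\cL^k$ are the generalized theta functions of level $k$. In characteristic zero the dimension of this space is the Verlinde number $V_{G,g}(k)$. The $(q-1)$st tensor power of a one-dimensional $\Fq$-vector space has a canonical generator. Hence a theta function $s$ of level $q-1$ defines a function $\phi_s \colon \Bun_G(\Fq) \to \Fq$.

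\begin{thm} \label{thetathm}
Let $G$ be split, simply connected and almost simple. For every $X$ and every $q$, the map $s \mapsto \phi_s$ is injective on $H^0(\Bun_G, \cL^{q-1})$, and each $\phi_s$ is supersingular. The space of supersingular forms has dimension at least $V_{G,g}(q-1)$.
\end{thm}

For $g \geq 2$ the number $V_{G,g}(q-1)$ grows like $q^{\dim \Bun_G}$. This is large enough to have consequences for cusp forms in characteristic zero, which we work out for $\GL_n$.

Fix $n, g \geq 2$. Consider the everywhere unramified cuspidal representations $\pi$ of $\GL_n(\mathbb{A})$ over $\Qb$ with central character of finite order. The eigenvalues $a_{i,x}(\pi)$ of the standard Hecke operators $T_{i,x}$ are algebraic integers. We call $\pi$ \emph{supersingular} if
$$|a_{i,x}(\pi)|_p < 1 \qquad \text{for all closed points } x \text{ and all } 0 < i < n.$$
Let $C(X)$ be the number of $\pi$ up to twisting by characters of the degree, and let $C^{\sss}(X)$ be the number of supersingular classes among them. The function $V_{\SL_n, g}(k)$ is a polynomial in $k$ of degree $(n^2-1)(g-1)$. We denote its leading coefficient by $v_{n,g} > 0$. Our main theorem is the following.

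\begin{thm} \label{mainthm}
There are constants $A, c > 0$, depending only on $n$ and $g$, such that the following hold for every prime $p$ and every curve $X$ of genus $g$ over $\mathbb{F}_{p^f} = \Fq$.
\begin{enumerate}[{\normalfont (i)}]
\item We have $C^{\sss}(X)/C(X) \geq v_{n,g} - A q^{-1/2}$.
\item If $n = 2$, then
$$\frac{C^{\sss}(X)}{C(X)} \geq \frac{4\, \zeta(2g-2)}{(2\pi^2)^{g-1}} - A q^{-1/2},$$
where $\zeta$ is the Riemann zeta function. For $g = 2$ the main term is $1/3$.
\item We have $C^{\sss}(X)/C(X) \geq 1 - A e^{-cf}$.
\end{enumerate}
\end{thm}

Part (iii) has an analogue for mod $p$ forms on other groups. For a finite subscheme $Z \subset X$, let $\Bun_{G,Z}$ be the stack of $G$-bundles trivialized along $Z$.

\begin{thm} \label{generalthm}
Let $G$ be as in Theorem \ref{thetathm} and let $Z \neq \emptyset$. There are a dense open subscheme $Y \subset \Bun_{G,Z}$ and a constant $\epsilon > 0$ with the following property. As $Q$ runs over the powers of $q$, the mod $p$ forms on $\Bun_{G,Z}(\mathbb{F}_Q)$ that are supersingular at all points outside $Z$ restrict to a subspace of codimension $O(Q^{\dim Y - \epsilon})$ in the space of all functions on $Y(\mathbb{F}_Q)$.
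\end{thm}

\subsection{Connections with the $p$-adic Langlands program}
The aim of \cite{Cass} is to bring the methods of the geometric Langlands program to bear on mod $p$ Hecke algebras. Our results are global statements of this kind, and they have the following meaning on the Galois side.

The Frobenius eigenvalues at $x$ of the local system attached to $\pi$ are, after a Tate twist, the roots of
$$\sum_{i=0}^n (-1)^i q_x^{i(i-1)/2} a_{i,x}(\pi)\, t^{n-i}.$$
V.~Lafforgue \cite{Lafforgue} observed that the $q_x$-adic Newton polygon therefore lies on or above the polygon with slopes $0, 1, \dots, n-1$. Drinfeld and Kedlaya \cite{DK} refined this bound using $F$-isocrystals. The representation $\pi$ is supersingular exactly when, at every closed point of $X$, the two polygons meet only at their endpoints. The total number of these local systems was determined by Drinfeld \cite{Drinfeld} in rank two and by Yu \cite{Yu} in general. Theorem \ref{mainthm} shows that a positive proportion of them stay strictly inside Lafforgue's bound everywhere, even over the prime field.

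Our estimates are lower bounds, and we do not determine the exact density when $f$ is fixed. There is heuristic evidence that $1/3$ is the true value for $n = g = 2$ and $q = p$. In that case the irreducible representations $\pi_1(X) \to \SL_2(\Fb)$ give fixed points of Frobenius pullback on the moduli space of bundles. For a general curve this rational map has degree $(p^3+2p)/3$ by \cite{Osserman}.

\subsection{Theta functions and $\mathbb{F}_p$-sheaves}
Here is the geometric reason for Theorem \ref{thetathm}. A section $s$ of $\cL^{q-1}$ defines an \'etale sheaf $\mathcal{K}_s$ by the Artin--Schreier sequence
$$0 \longrightarrow \mathcal{K}_s \longrightarrow \cL^{-1} \xrightarrow{\ v \,\mapsto\, v - s v^q\ } \cL^{-1} \longrightarrow 0.$$
As in \cite{Cass}, the cohomology of such a sheaf on $\Gr_{\leq \mu}$ can be computed on a Demazure resolution. This resolution is fibered in projective lines on which $\cL^{-1}$ restricts to $\cO(-1)$, so the cohomology vanishes. In the body of the paper we argue directly with functions, and this vanishing becomes a power sum identity of Chevalley--Warning type.

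\subsection{Outline}
In Section \ref{lines} we study products of lines in $\Bun_G$, and in Section \ref{theta} we use them to prove Theorem \ref{thetathm}. In Section \ref{cusp} we pass to cusp forms and prove parts (i) and (ii) of Theorem \ref{mainthm}. The point is that cusp forms have small codimension among all functions on an explicit finite set of bundles. In Section \ref{twists} we show that the Frobenius twists of theta functions span almost all functions, which gives the remaining results. The count of base $p$ digits in that section is similar to the one used by Guo, Kopparty and Sudan \cite{GKS} for lifted Reed--Solomon codes.

\section{Lines in the moduli stack of bundles} \label{lines}

\subsection{Background}
In Sections \ref{lines} and \ref{theta} we treat two cases in parallel.
\begin{enumerate}[(A)]
\item The group $G$ is split, simply connected and almost simple, and $\cM = \Bun_G$. By Faltings \cite{FaltingsLoop}, the geometric Picard group of $\cM$ is generated by a line bundle $\cL$ of degree one on the one-dimensional Schubert variety of the affine Grassmannian. This bundle exists in families of curves, including in mixed characteristic. It descends to $\Fq$ because $\cM$ has a rational point.
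\item The group $G$ is $\GL_n$ with $n \geq 2$. We fix a line bundle $\cD$ of degree $n(g-1)$ on $X$, and $\cM = \cM_{\cD}$ is the fiber over $\cD$ of the determinant map from $\Bun_G$ to the Picard scheme. The fiber of $\cL$ at $E$ is $\det R\Gamma(X,E)^{-1}$. Scalars act trivially on it because $\chi(E) = 0$.
\end{enumerate}
In both cases $\cM$ is smooth and geometrically connected. In case (B) we extend functions on $\cM(\Fq)$ by zero to $\Bun_G(\Fq)$.

Write $V(k) = V_{G_{\mathrm{der}},g}(k)$. For a curve in characteristic zero, $H^0(\cM, \cL^k)$ has dimension $V(k)$; see \cite{BL, FaltingsVerlinde, L-S, Teleman}. For $\SL_2$ the formula is
$$V(k) = \left(\frac{k+2}{2}\right)^{g-1} \sum_{j=1}^{k+1} \left(\sin \frac{\pi j}{k+2}\right)^{2-2g}.$$
In particular, for $g \geq 2$,
\begin{equation} \label{volume}
v_{2,g} = \frac{2\,\zeta(2g-2)}{(2\pi^2)^{g-1}}.
\end{equation}

\begin{lem} \label{semicont}
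We have $\dim_{\Fq} H^0(\cM, \cL^k) \geq V(k)$.
\end{lem}

\begin{proof}
Lift $X$, and $\cD$ in case (B), to $R = W(\Fb)$. The stack $\cM_R$ is smooth over $R$ with irreducible special fiber. Thus the order of vanishing along the special fiber defines a norm on the finite-dimensional space $H^0(\cM_{R[1/p]}, \cL^k)$, with unit ball $H^0(\cM_R, \cL^k)$. Since $R$ is complete, the unit ball is free of rank $V(k)$. Its reduction modulo $p$ injects into $H^0(\cM_{\Fb}, \cL^k)$.
\end{proof}

\subsection{Products of lines}
Fix a closed point $x$ with uniformizer $\varpi$, and let $I \subset K = G(\cO_x)$ be the standard Iwahori subgroup. For a simple affine reflection $\sigma$, let $P_\sigma \supset I$ be the corresponding parahoric subgroup. Let $\sigma_0$ be the unique simple affine reflection that is not in the finite Weyl group $W$.

\begin{defn}
A \emph{line at $x$} is a family of bundles $(hy)_{y \in P_{\sigma_0}/I}$, where $h \in G(\mathbb{A})$. It is parametrized by $P_{\sigma_0}/I = \mathbb{P}^1(\kappa_x)$.
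\end{defn}

For $\GL_n$, a line consists of the bundles lying strictly between two fixed bundles $E_1 \subset E_2$ with $E_2/E_1 \cong \kappa_x^2$. The determinant is constant along a line, and the inverse determinant of cohomology has degree one on it.

Let $h$ represent a point of $\cM$, and let $x_1, \dots, x_r$ be distinct closed points. Modifying the bundle independently at these points gives a morphism
\begin{equation} \label{beta}
\beta \colon B = \prod_{i=1}^r \Res_{\kappa_{x_i}/\Fq} \mathbb{P}^1 \longrightarrow \cM, \qquad (y_1, \dots, y_r) \mapsto h y_1 \cdots y_r.
\end{equation}
Over $\Fb$ the variety $B$ is a product of projective lines, and $\beta^* \cL$ has degree one on each of them. Hence $\beta^*\cL$ is the exterior product of the norms of the bundles $\cO(1)$.

\begin{lem} \label{polylem}
Let $s \in H^0(B, \beta^* \cL^{q-1})$, and let $\phi_s$ be the associated function on $B(\Fq)$.
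\begin{enumerate}[{\normalfont (i)}]
\item If $\phi_s = 0$ then $s = 0$.
\item If $r = 1$ then $\sum_{b \in B(\Fq)} \phi_s(b) = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $m_i = \deg x_i$ and $q_i = q^{m_i}$. Over $\Fb$ the $i$th factor of $B$ has homogeneous coordinates $(a_{ij} : b_{ij})$ for $0 \leq j < m_i$. The space of sections has the basis
$$\prod_{i,j} a_{ij}^{e_{ij}} b_{ij}^{q-1-e_{ij}}, \qquad 0 \leq e_{ij} \leq q-1.$$
At the rational point given by $(a_i : b_i) \in \mathbb{P}^1(\kappa_{x_i})$ we have $a_{ij} = a_i^{q^j}$ and $b_{ij} = b_i^{q^j}$. The basis element above therefore defines the function
$$\prod_i a_i^{e_i} b_i^{q_i - 1 - e_i}, \qquad e_i = \sum_j e_{ij} q^j.$$
Each tuple $(e_i)$ with $0 \leq e_i \leq q_i - 1$ occurs exactly once. These functions are linearly independent already on the locus where all $b_i = 1$, which proves (i).

For (ii), recall that $\sum_{a \in \kappa_{x_1}} a^e = 0$ unless $e$ is a positive multiple of $q_1 - 1$. The integers $e_1$ and $q_1 - 1 - e_1$ cannot both be such multiples. So each basis function sums to zero over $\kappa_{x_1}^2$. It vanishes at the origin, and every point of $\mathbb{P}^1(\kappa_{x_1})$ has $q_1 - 1 \equiv -1 \pmod p$ representatives.
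\end{proof}

\begin{lem} \label{dominant}
One can choose $h$ and $x_1, \dots, x_r$ so that $\beta$ is smooth at the base point of $B$.
\end{lem}

\begin{proof}
Let $\mathfrak{g}$ be the Lie algebra of $G_{\mathrm{der}}$. We first note that the $G$-conjugates of a long root vector span $\mathfrak{g}$ in every characteristic. Their span is an ideal containing all long root vectors. Every short root is $\alpha + \gamma$ with $\alpha$ long and $\gamma$ short, and then $[e_\alpha, e_\gamma] = \pm e_{\alpha+\gamma}$. So the ideal contains all root vectors and all coroots. The coroots span the Lie algebra of the maximal torus because $G_{\mathrm{der}}$ is simply connected. It follows that the $G(\kappa_x)$-conjugates of a long root vector span $\mathfrak{g} \otimes \kappa_x$ once $\kappa_x$ is large.

Choose $E \in \cM(\Fq)$ and let $\mathfrak{g}_E$ be the associated bundle. The space $H^1(X, \mathfrak{g}_E)$ surjects onto the tangent space of $\cM$ at $E$. The tangent directions of a line at $x$ through $E$ are the images in $H^1(X, \mathfrak{g}_E)$ of the polar parts $\kappa_x \varpi^{-1} e$, where $e$ is a long root vector in the fiber of $\mathfrak{g}_E$ at $x$. Multiplying $h$ on the right by an element of $G(\cO_x)$ replaces $e$ by any chosen conjugate, and it does not affect the lines at other points.

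Suppose the lines chosen so far do not span $H^1(X, \mathfrak{g}_E)$. By Serre duality some nonzero $\eta \in H^0(X, \mathfrak{g}_E^\vee \otimes \Omega^1_X)$ annihilates all their tangent directions. Pick a new point $x$ of large degree with $\eta(x) \neq 0$, and a conjugate $e$ with $\langle \eta(x), e \rangle \neq 0$. The functional
$$t \mapsto \operatorname{tr}_{\kappa_x/\Fq} \operatorname{res}_x \langle \eta, t \varpi^{-1} e \rangle$$
is nonzero on $\kappa_x$, so this line enlarges the span. After finitely many steps the differential of $\beta$ is surjective.
\end{proof}

\section{Theta functions as automorphic forms} \label{theta}

We first show that supersingularity can be checked on lines. The next two results also apply to $\Bun_{G,Z}$ at points $x \notin Z$, because a line at $x$ preserves the level structure.

\begin{lem} \label{demazure}
Let $\phi$ be a mod $p$ automorphic form whose sum over every line at $x$ is zero. Then $\phi$ is supersingular at $x$.
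\end{lem}

\begin{proof}
Let $\mu$ be dominant and non-central. Let $w$ be the element of the Iwahori--Weyl group that has minimal length in $wW$ and for which $IwK/K$ is dense in $\Gr_{\leq \mu}$. Choose a reduced expression $w = \omega \tau_1 \cdots \tau_l$, where $\omega$ has length zero and the $\tau_i$ are simple affine reflections. We have $l = \dim \Gr_{\leq \mu} > 0$, and minimality forces $\tau_l = \sigma_0$. We claim that
\begin{equation} \label{demeq}
(T_{\mu,x} \phi)(h) = \sum_{y_1 \in P_{\tau_1}/I} \cdots \sum_{y_l \in P_{\tau_l}/I} \phi(h \omega y_1 \cdots y_l).
\end{equation}
The innermost sum is a sum over a line, so the claim implies the lemma.

Let $(T_v)$ be the standard basis of the mod $p$ Iwahori--Hecke algebra. For a simple reflection $\tau$, the product $T_v(1 + T_\tau)$ is $T_v + T_{v\tau}$ if $v\tau > v$, and it is zero otherwise. Induction and the lifting property of the Bruhat order give
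$$T_\omega (1 + T_{\tau_1}) \cdots (1 + T_{\tau_l}) = \sum_{v \leq w} T_v.$$
Moreover $T_v * 1_K = q_x^{\ell(v) - \ell(v')} 1_{IvK}$, where $v'$ is the minimal element of $vW$. Only the minimal representatives survive modulo $p$. Hence $\sum_{v \leq w} T_v * 1_K$ is the characteristic function of $\Gr_{\leq \mu}(\kappa_x)$, which proves (\ref{demeq}).
\end{proof}

\begin{prop} \label{ssprop}
For every section $s$ of $\cL^{q-1}$ and every $i \geq 0$, the function $\phi_s^{p^i}$ is supersingular.
\end{prop}

\begin{proof}
By Lemma \ref{polylem} (ii), the sum of $\phi_s$ over every line is zero. The same is true for $\phi_s^{p^i}$, since Frobenius is additive. Now apply Lemma \ref{demazure}.
\end{proof}

\begin{prop} \label{injprop}
The map $s \mapsto \phi_s$ is injective on $H^0(\cM, \cL^{q-1})$.
\end{prop}

\begin{proof}
Choose $\beta$ as in Lemma \ref{dominant}. If $\phi_s = 0$ then $\beta^* s = 0$ by Lemma \ref{polylem} (i). Thus $s$ vanishes on a nonempty open substack of the integral stack $\cM$.
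\end{proof}

\begin{proof}[Proof of Theorem \ref{thetathm}]
Combine Propositions \ref{ssprop} and \ref{injprop} with Lemma \ref{semicont} in case (A).
\end{proof}

\section{Cusp forms for $\GL_n$} \label{cusp}

In this section $G = \GL_n$ and $n, g \geq 2$. Put
$$d = (n^2-1)(g-1), \qquad D = d + g = n^2(g-1) + 1.$$
All implied constants depend only on $n$ and $g$. We call a quantity \emph{negligible} if it is $O(q^{D - 1/2})$.

\subsection{Counting bundles}
Fix a line bundle $\cO(1)$ of degree one on $X$. Let $\cB$ be the set of isomorphism classes of rank $n$ bundles, modulo tensoring with powers of $\cO(1)$. It is the disjoint union of subsets $\cB_j$ indexed by the degree $j \in \mathbb{Z}/n$. We identify $\cB_0$ with the set of bundles of degree $n(g-1)$.

Let $U \subset \cB$ consist of the bundles whose consecutive Harder--Narasimhan slopes differ by at most $2g-2$. Let $U^{\mathrm{st}} \subset U$ consist of the geometrically stable bundles. If $E \notin U$, then Serre duality gives a decomposition
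\begin{equation} \label{split}
E = E' \oplus E'', \qquad \Ext^1(E'', E') = 0, \qquad \mu(E') > \mu(E).
\end{equation}

\begin{lem} \label{count}
For every $j$, both $|U_j|$ and $|U_j^{\mathrm{st}}|$ differ from $q^D$ by a negligible quantity.
\end{lem}

\begin{proof}
The set $U_j^{\mathrm{st}}$ is the set of rational points of the moduli space of stable bundles, which is geometrically irreducible of dimension $D$. As $X$ varies, these spaces form a family of finite type over $\mathbb{Z}$ by \cite{Langer}. So the Lang--Weil estimate applies uniformly.

For $U_j$ we use results of Schiffmann \cite{Schiffmann} and Mellit \cite{Mellit}. The number of geometrically indecomposable bundles of rank $r$ and fixed degree is a universal polynomial in the Weil numbers of $X$, independent of the degree, with leading term $q^{r^2(g-1)+1}$. Taking $r = n$ bounds the number of geometrically indecomposable elements of $U_j$ by $q^D + O(q^{D-1/2})$.

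Any other $E \in U_j$ is a direct sum of pushforwards of geometrically indecomposable bundles of ranks $r_i$ on the curves $X \otimes \mathbb{F}_{q^{m_i}}$. Here $\sum m_i r_i = n$ and $t = \sum m_i \geq 2$. The slopes of the summands lie between the extreme slopes of $E$, so only boundedly many numerical types occur. We have $n^2 - \sum m_i r_i^2 \geq t(t-1)$, and therefore
$$\sum_i m_i \left( r_i^2 (g-1) + 1 \right) \leq n^2(g-1) - t(t-1) + t \leq D - 1.$$
Each numerical type thus contributes $O(q^{D-1})$ bundles.
\end{proof}

\subsection{The cuspidal lattice}
The Hecke operators act on $\mathbb{Z}_p[\cB]$ by
$$T_{i,x}[E] = \sum [E'], \qquad E(-x) \subset E' \subset E, \quad \dim_{\kappa_x} E/E' = i.$$
This action is dual to the action on functions. Let $\cS \subset \mathbb{Z}_p[\cB]$ consist of the sums $\sum c_E [E]$ for which the function $E \mapsto c_E |\Aut E|$ is cuspidal. Under this correspondence $T_{i,x}$ becomes the operator $T_{n-i,x} T_{n,x}^{-1}$ on functions. Hence $\cS = \bigoplus_j \cS_j$ is a saturated, Hecke-stable submodule.

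If $E$ is as in (\ref{split}), the constant term of a function at $(E', E'')$ is a nonzero multiple of its value at $E$. Therefore $\cS \subset \mathbb{Z}_p[U]$.

Every twist class of cuspidal representations has a member that is invariant under $\cO(1)$. This member is unique up to the characters $\xi^{\deg}$ with $\xi^n = 1$. By multiplicity one, $\cS \otimes \Qb$ is a direct sum of nonzero graded subspaces indexed by the twist classes. Each graded piece of such a subspace has dimension at most one. All $n$ pieces have dimension one when the $n$ twists are distinct, that is, when the class is absolutely cuspidal.

\begin{lem} \label{weyl}
Both $C(X)$ and $\rk \cS_0$ differ from $q^D$ by a negligible quantity.
\end{lem}

\begin{proof}
By Yu's theorem \cite{Yu}, the number $C^{\mathrm{abs}}$ of absolutely cuspidal classes is a universal polynomial in the Weil numbers of $X$ with leading term $q^D$. The preceding discussion gives
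$$C^{\mathrm{abs}} \leq \rk \cS_0 \leq |U_0|, \qquad n\, C^{\mathrm{abs}} + \left( C(X) - C^{\mathrm{abs}} \right) \leq |U|.$$
Now apply Lemma \ref{count}.
\end{proof}

Let $\mathbb{T} \subset \End(\cS)$ be the finite $\mathbb{Z}_p$-algebra generated by the Hecke operators. Let $J$ be the ideal generated by the $T_{i,x}$ with $0 < i < n$. Since $\mathbb{T}$ is a product of local rings, there is a decomposition
$$\cS = \cS^{\sss} \oplus \cS'$$
such that $J$ is topologically nilpotent on $\cS^{\sss}$ and $J\cS' = \cS'$.

The space $\cS^{\sss} \otimes \Qb$ is spanned by the supersingular eigenforms. Supersingularity is preserved by twisting, so both summands are graded, and
\begin{equation} \label{rankbound}
C^{\sss}(X) \geq \rk \cS_0^{\sss}.
\end{equation}

\begin{prop} \label{transfer}
Let $H$ be an $\Fb$-vector space of supersingular functions on $\cB$ supported in $U_0$. Let $S \subset \cS_0^{\sss} \otimes \Fb$ be a subspace annihilated by $H$. Then
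$$C^{\sss}(X) \geq \dim H + \dim S - O(q^{D-1/2}).$$
\end{prop}

\begin{proof}
Because $\cS_0$ is saturated in $\mathbb{Z}_p[U_0]$, the restriction map $H \to (\cS_0 \otimes \Fb)^\vee$ has a kernel of dimension at most $|U_0| - \rk \cS_0$. This is negligible by Lemmas \ref{count} and \ref{weyl}. A supersingular function annihilates $J\cS$, and in particular $\cS'$. So the image of $H$ lies in the dual of $(\cS_0^{\sss} \otimes \Fb)/S$. We conclude by (\ref{rankbound}).
\end{proof}

For $\cD \in \Pic^{n(g-1)}(X)$, let $\Theta_{\cD}$ be the $\Fb$-span of the functions $\phi_s$ with $s \in H^0(\cM_{\cD}, \cL^{q-1})$. We regard these as functions on $\cB_0$. Put $\Theta = \bigoplus_{\cD} \Theta_{\cD}$.

\begin{lem} \label{support}
The space $\Theta$ consists of supersingular functions supported in $U_0$, and
$$\dim \Theta \geq v_{n,g}\, q^D - O(q^{D-1/2}).$$
\end{lem}

\begin{proof}
Supersingularity is Proposition \ref{ssprop}. If $E$ has degree $n(g-1)$ and is as in (\ref{split}), then $\chi(E') > 0$. The subgroup scheme $\mathbb{G}_m \subset \Aut E$ that scales $E'$ acts on the fiber of $\cL^{q-1}$ with nonzero weight. So every section vanishes at $E$.

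There are $q^g + O(q^{g-1/2})$ choices for $\cD$. Each $\Theta_{\cD}$ has dimension at least $V(q-1)$, by Proposition \ref{injprop} and Lemma \ref{semicont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} (i)]
Apply Proposition \ref{transfer} with $H = \Theta$ and $S = 0$, and use Lemmas \ref{weyl} and \ref{support}.
\end{proof}

\subsection{Rank two}
Suppose now that $n = 2$. We gain a factor of two by showing that theta functions are isotropic for the Petersson pairing.

\begin{lem} \label{isotropic}
Let $\phi, \psi \in \Theta$, and suppose $\phi$ is supported in $U_0^{\mathrm{st}}$. Then
$$\sum_{E \in U_0^{\mathrm{st}}} \phi(E) \psi(E) = 0.$$
\end{lem}

\begin{proof}
We may assume that $\phi, \psi \in \Theta_{\cD}$. For a line bundle $\cN$, let $\nu_{\cN}(E)$ be the number of subbundles of $E$ isomorphic to $\cN$. We first show that
\begin{equation} \label{subsum}
\sum_E \nu_{\cN}(E)\, \phi(E) \psi(E) = 0.
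\end{equation}
Write $\deg \cN = g - 1 - a$. If $a \leq 0$ then $\nu_{\cN}$ vanishes on stable bundles, so we assume $a \geq 1$.

The space $\mathsf{V} = \Ext^1(\cD \otimes \cN^{-1}, \cN)$ has dimension $2a + g - 1$. The universal extension gives a morphism $\mathsf{V} \to \cM_{\cD}$, $\xi \mapsto E_\xi$, together with a trivialization of the pullback of $\cL$. The isomorphism $E_\xi \cong E_{t\xi}$ that scales $\cN$ by $t$ acts on $\cL$ by $t^{-\chi(\cN)} = t^a$. Hence a section of $\cL^{k}$ pulls back to a homogeneous polynomial of degree $ka$.

It follows that $\phi(E_\xi) \psi(E_\xi)$ is given by a polynomial of degree
$$2a(q-1) < (q-1) \dim \mathsf{V}.$$
Every monomial of this polynomial has some exponent less than $q-1$, so its sum over $\mathsf{V}$ is zero. A geometrically stable bundle $E$ is isomorphic to $E_\xi$ for exactly $(q-1)\nu_{\cN}(E)$ values of $\xi$. This proves (\ref{subsum}).

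Now fix $\cN_0$ of negative degree. By Riemann--Roch, $\Hom(\cN_0, E) \neq 0$ for every $E$ of degree $2g-2$. Sorting the subsheaves of $E$ isomorphic to $\cN_0$ according to their saturations, we get
$$\sum_{\Delta \geq 0} \nu_{\cN_0(\Delta)}(E) = |\mathbb{P}\Hom(\cN_0, E)| \equiv 1 \pmod p,$$
where $\Delta$ runs over effective divisors. The lemma follows by summing (\ref{subsum}) over $\cN = \cN_0(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} (ii)]
For $\phi \in \Theta$ put $m_\phi = \sum_E \phi(E)[E]$. Let $\Theta'$ be the space of those $\phi \in \Theta$ that are supported in $U_0^{\mathrm{st}}$ and satisfy $m_\phi \in \cS_0 \otimes \Fb$. By Lemmas \ref{count} and \ref{weyl}, it has negligible codimension in $\Theta$.

Only finitely many systems of eigenvalues occur in $\cS' \otimes \Fb$, and none of them vanishes on all the $T_{1,x}$. Hence some $\Fb$-linear combination $T$ of the $T_{1,x}$ is invertible on $\cS' \otimes \Fb$.

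Let $\phi \in \Theta'$, and let $E$ and $E'$ be geometrically stable. Both have automorphism group $\Fq^\times$. So the number of elementary submodifications of $E$ at $x$ isomorphic to $E'$ equals the number of elementary supermodifications of $E'$ at $x$ isomorphic to $E$. The coefficient of $[E']$ in $T_{1,x} m_\phi$ is therefore $(T_{1,x}\phi)(E'(x))$, which is zero.

Since $T m_\phi \in \cS \otimes \Fb$, it follows that $T m_\phi$ is supported in $U \setminus U^{\mathrm{st}}$, a set of negligible size. Thus
$$\Theta'' = \{ \phi \in \Theta' : T m_\phi = 0 \}$$
has negligible codimension in $\Theta$.

By the choice of $T$, the space $S = \{ m_\phi : \phi \in \Theta'' \}$ lies in $\cS_0^{\sss} \otimes \Fb$. It is annihilated by $\Theta$ by Lemma \ref{isotropic}. Proposition \ref{transfer} now gives
$$C^{\sss}(X) \geq 2 \dim \Theta - O(q^{D-1/2}).$$
We conclude using Lemmas \ref{weyl} and \ref{support} and formula (\ref{volume}).
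\end{proof}

\section{Frobenius twists of theta functions} \label{twists}

When $f > 1$, the functions $\phi_s^{p^i}$ of Proposition \ref{ssprop} can span a much larger space than the $\phi_s$ alone. The following statement quantifies this.

\begin{prop} \label{digits}
Fix positive integers $d \leq N$, $k$ and $\delta$. There are constants $A, c > 0$ with the following property. Let $q = p^f$, and let $\Sigma \subset \Fq^N$ be a subset such that the fibers of the projection to the first $d$ coordinates have at most $\delta$ elements. Then the functions
$$u^{p^i}, \qquad i \geq 0, \quad u \text{ a monomial of degree at most } (q-1)/k,$$
span a subspace of codimension at most $A q^d e^{-cf}$ in the space of functions on $\Sigma$.
\end{prop}

\begin{proof}
Let $y_1, \dots, y_N$ be the coordinates. The characteristic function of a fiber is a polynomial in $y_1, \dots, y_d$ with all exponents at most $q-1$. Within a fiber, the characteristic function of a point is a product of fewer than $\delta$ affine-linear functions. So the functions on $\Sigma$ are spanned by the products
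$$y^e w = y_1^{e_1} \cdots y_d^{e_d}\, w, \qquad 0 \leq e_j \leq q-1,$$
where $w$ runs over the monomials of degree less than $\delta$. The number of such $w$ is bounded in terms of $N$ and $\delta$.

Put $M = 2k(d + \delta)$, and let $P = p^b$ be the smallest power of $p$ with $P \geq M$. Then $b \leq \lceil \log_2 M \rceil$. For $1 \leq t \leq f/b$, call $e$ \emph{good at $t$} if the coefficient of $P^{t-1}$ in the base $P$ expansion of every $e_j$ is less than $\lfloor P/M \rfloor$.

Suppose $e$ is good at $t$, and put $i = bt$. Write $e_j = e_j' + p^i e_j''$ with $0 \leq e_j' < p^i$. Then $e_j' + 1 \leq p^i/M$ and $e_j'' < p^{f-i}$. Consider the monomial
$$u = w^{p^{f-i}} \prod_{j=1}^d y_j^{\,p^{f-i} e_j' + e_j''}.$$
Since $y_j^q = y_j$ on $\Sigma$, we have $u^{p^i} = y^e w$ there. Moreover
$$\deg u \leq p^{f-i} \Big( \delta + \sum_j (e_j' + 1) \Big) \leq \frac{q(\delta + d)}{M} = \frac{q}{2k} \leq \frac{q-1}{k}.$$
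So $y^e w$ lies in the required span.

For a uniformly random $e$, the events that $e$ is good at $t$ are independent. Each has probability at least $(2M)^{-d}$. The number of $e$ that are good at no $t$ is therefore at most
$$q^d \left( 1 - (2M)^{-d} \right)^{\lfloor f/b \rfloor},$$
and the proposition follows.
\end{proof}

We will apply this as follows. Let $\theta$ be a section of $\cL$, and let $z_1, \dots, z_N$ be sections of $\cL^k$. On the locus $\theta \neq 0$ put $y_j = z_j/\theta^k$. If $y^a$ is a monomial of degree $|a| \leq (q-1)/k$, then at rational points of this locus we have
\begin{equation} \label{homogenize}
y^a = \phi_s, \qquad s = \theta^{\,q-1-k|a|} z^a \in H^0(\cL^{q-1}).
\end{equation}
By Proposition \ref{ssprop}, all of the functions $u^{p^i}$ in Proposition \ref{digits} are then restrictions of supersingular forms.

\begin{proof}[Proof of Theorem \ref{mainthm} (iii)]
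We use the notation of Section \ref{cusp}. Fix $\cD$, and let $\theta \in H^0(\cM_{\cD}, \cL)$ be the canonical section, which vanishes where $H^0(X,E) \neq 0$. It is nonzero, as one sees over $\Fb$ from a general sum of line bundles of degree $g-1$ with determinant $\cD$.

The moduli spaces of semistable bundles with fixed determinant, polarized by a power of $\cL$, form a projective family of finite type over $\mathbb{Z}$ by \cite{Langer}. Also, the unstable locus has codimension at least two in $\cM_{\cD}$. So there are $k$, $N$ and $\delta$, depending only on $n$ and $g$, and sections
$$z_0 = \theta^k, z_1, \dots, z_N \in H^0(\cM_{\cD}, \cL^k)$$
with the following properties. They separate geometrically stable bundles, and they map the semistable locus onto a $d$-dimensional subvariety of $\mathbb{P}^N$ of degree at most $\delta$.

By enlarging $A$ we may assume $q > \delta$. After a linear change of $z_1, \dots, z_N$, the forms $z_0, \dots, z_d$ then have no common zero on this subvariety. They define a finite map to $\mathbb{P}^d$ whose fibers have at most $\delta$ points.

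Let $\Sigma_{\cD}$ be the set of geometrically stable bundles with determinant $\cD$ on which $\theta \neq 0$. The condition on $\theta$ removes $O(q^{d-1})$ bundles. Hence Lemma \ref{count} gives
$$\sum_{\cD} |\Sigma_{\cD}| = q^D + O(q^{D-1/2}).$$

Let $H$ be the span of all the functions $\phi_s^{p^i}$, as $\cD$, $s$ and $i$ vary. It consists of supersingular functions supported in $U_0$. Applying Proposition \ref{digits} and (\ref{homogenize}) to each $\Sigma_{\cD}$, we obtain
$$\dim H \geq q^D \left( 1 - O(e^{-cf}) - O(q^{-1/2}) \right).$$
As $q^{-1/2} \leq 2^{-f/2}$, the result follows from Proposition \ref{transfer} and Lemma \ref{weyl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generalthm}]
Choose a faithful representation of $G$, and write $\mathcal{V}_E$ for the vector bundle associated to a $G$-bundle $E$. The locus in $\Bun_{G,Z}$ where $H^0(X, \End(\mathcal{V}_E)(-Z)) = 0$ is open and contains the trivial bundle. Its points have trivial automorphism group schemes. So $\Bun_{G,Z}$ has a dense affine open subscheme $Y$.

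The map $\Bun_{G,Z} \to \Bun_G$ is a torsor under $\Res_{Z/\Fq} G$. This group is smooth and connected, with no nontrivial characters and trivial Picard group. Hence every line bundle on $\Bun_{G,Z}$ is equivariant, and so it is a power of $\cL$. By Lemma \ref{semicont} there is a nonzero section $\theta$ of $\cL$.

Considering polar divisors, we see that every rational function on $Y$ is a ratio of two sections of a positive power of $\cL$. The function field of $Y$ is therefore generated by finitely many functions $y_j = z_j/\theta^k$ with a common $k$. After reordering them and shrinking $Y$, we may assume that $\theta$ does not vanish on $Y$, that the $y_j$ define an immersion, and that the first $\dim Y$ of them define a quasi-finite map.

These data do not depend on $Q$. Write $Q = p^{f'}$, and apply Proposition \ref{digits} and (\ref{homogenize}) over $\mathbb{F}_Q$ to $\Sigma = Y(\mathbb{F}_Q)$. The codimension in question is $O(Q^{\dim Y} e^{-cf'})$, so we may take $\epsilon = c/\log p$.
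\end{proof}

\end{document}
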